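\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\dg}{^{\circ}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\title{Optimality of the Icosahedral Layout of 32 Points on the Sphere:\\
Covering, Volume, and Isoperimetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study three classical extremal problems for 32 points on the unit sphere. The conjectured solution of each consists of the twelve vertices and twenty face directions of a regular icosahedron. We prove all three conjectures, with uniqueness. This layout gives the thinnest covering of the sphere by 32 equal caps. Its convex hull has the largest volume among polyhedra with 32 vertices in the unit ball. Its polar, a truncated icosahedron, has the least surface area among convex polyhedra with 32 faces and given volume. The proofs relax a layout to a list of sixty triangles and put prices on their areas and angles. One piecewise linear price on angles records that vertex degrees are integers, and it makes all three relaxations exact.
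\end{abstract}

\section{Introduction}

A layout of $N$ points on a sphere can be judged by its covering radius, by the volume of its convex hull, or by the surface area of the polyhedron bounded by its tangent planes. All three criteria favor a triangulation into equal equilateral triangles, and the classical inequalities of L.~Fejes T\'oth (1953) compare every layout with this ideal. For $N\ge4$ the ideal exists only when $N=4$, $6$, or $12$. For other $N$ the triangles must be distorted, and an exact solution has to account for the cost of the distortion.

For $N=32$ the three problems have a common candidate, the centers of the panels of a soccer ball. Goldberg (1935) proposed the corresponding polyhedron for the isoperimetric problem, and numerical searches return the same layout for covering and for volume. The candidate misses the classical bounds by less than one percent. Enumerating the triangulations with 32 vertices is impractical, so a matching bound has to apply to all combinatorial types at once.

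This paper gives such a bound for each problem. The method comes from Chen and Xie (2026), who prove that an irregular hexagon is asymptotically optimal in a planar location--routing problem. They keep only a few totals over the triangles of a layout and attach prices to these totals. They then add one function-valued price, chosen so that the irregular reference triangles minimize the net cost among all triangles. Their function prices disk overlaps along a tour. Ours prices the angles around a vertex.

\subsection{Literature review}

Beyond the cases settled by Fejes T\'oth's inequality, the covering problem was solved for $N=5,7$ by Sch\"utte (1955), for $N=10,14$ by G.~Fejes T\'oth (1969), and for $N=8$ by Wimmer (2017); see Borodachov (2022) for this list. The maximum volume is known for $N\le8$ (Berman and Hanes, 1970), for $N=9$ (Hoehner and Ledford, 2026), and for $N=12$. In the isoperimetric problem, Lindel\"of (1869) reduced the question to circumscribed polyhedra, and Goldberg (1935) and L.~Fejes T\'oth (1948) obtained the inequality that settles 4, 6, and 12 faces. Conjectured optima for larger $N$ appear in Schoen (1986), Tarnai and G\'asp\'ar (1991), Tarnai et al.\ (2013), and the tables of Hardin et al. To our knowledge, none of the three problems has been solved for any $N>14$.

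Several ingredients of our proofs have earlier sources. Integrality of vertex degrees is used by G.~Fejes T\'oth (1969), by Berman and Hanes (1970), and, for pentagonal tilings, by Chung et al.\ (2012). Our angle price has the shape of a rounding function of Gomory (1960). The signed splitting of a Voronoi moment over Delaunay triangles is studied in the plane by Edelsbrunner et al.\ (2017). Section~\ref{sec:side} adapts the side-triangle inequality of Chen and Xie (2026), including the sign pattern of its angular integrand. Their Abel equation is not needed, because our price function is explicit.

\subsection{Summary of contributions}

\begin{itemize}
\item Theorem~\ref{thm:cover} determines the thinnest covering of the sphere by 32 equal caps.
\item Theorem~\ref{thm:volume} determines the polyhedron of largest volume with 32 vertices in a ball.
\item Theorem~\ref{thm:iso} solves the isoperimetric problem for convex polyhedra with 32 faces.
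\end{itemize}

Section~\ref{sec:model} states the results, and Section~\ref{sec:relax} derives the common relaxation. Sections~\ref{sec:two} and~\ref{sec:iso} construct the multipliers. Section~\ref{sec:num} compares the optima with the classical bounds. Three supporting lemmas are proved in the appendices.

\paragraph{Notation.}
Distances on the unit sphere $S^2$ are geodesic. Angles are in radians, and the sign $\dg$ stands for the factor $\pi/180$. We put $z_+=\max\{z,0\}$. Each decimal is the value of a displayed elementary expression, or a root of a displayed equation in one variable. Decimals in equalities are rounded, and decimals in inequalities are bounds. No computer search enters the proofs.

\section{Model, reference construction, and main results}\label{sec:model}

The covering radius of a finite set $X\subset S^2$ is $\rho(X)=\max_{y\in S^2}\dist(y,X)$. Call $X$ a \emph{layout} if it has exactly 32 points and the origin is interior to $\conv X$. For a layout, the polyhedron
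\[
P(X)=\{y\in\mathbb R^3:\langle y,x\rangle\le1\text{ for all }x\in X\}
\]
is circumscribed about $S^2$. We write $F(X)$ for its surface area, so its volume is $F(X)/3$.

\subsection{The icosahedral layout}

Project a regular icosahedron onto $S^2$, and join the center of each face to the three vertices of that face. The result is a tiling by sixty copies of a triangle $\Delta_*$ with angles $72\dg,60\dg,60\dg$ and area $12\dg$. Let $X_*$ be its vertex set. Since $\Delta_*$ contains its circumcenter in its interior, the tiling is the radial projection of the faces of $\conv X_*$, a pentakis dodecahedron. The polyhedron $P(X_*)$ has twelve pentagons and twenty hexagons. Unlike the Archimedean truncated icosahedron, it has all its faces tangent to one sphere.

Let $R_*=\rho(X_*)$ and $F_*=F(X_*)$, and let $v_*$ be the volume of $\conv X_*$. With $\tau_*=\sin6\dg/\sin66\dg$, the formulas of Sections~\ref{sec:relax} and~\ref{sec:two} give
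\begin{align*}
T_*:=\tan^2R_*&=\tau_*/\cos^236\dg, & R_*&=22.6905\dg,\\
v_*&=40\tau_*\sin72\dg/(1+\tau_*)^2, & v_*&=3.504874,\\
F_*&=30\,T_*(\sin48\dg+2\sin72\dg), & F_*&=13.873255.
\end{align*}

\subsection{Main results}

\begin{theorem}[Thinnest covering]\label{thm:cover}
Every set $X$ of at most 32 points of $S^2$ satisfies $\rho(X)\ge R_*$. Equality holds only if $X$ is congruent to $X_*$.
\end{theorem}

\begin{theorem}[Largest volume]\label{thm:volume}
Every convex polyhedron with at most 32 vertices in the unit ball has volume at most $v_*$. Equality holds only for congruent copies of $\conv X_*$.
\end{theorem}

\begin{theorem}[Isoperimetric inequality]\label{thm:iso}
Every convex polyhedron with at most 32 faces, surface area $A$, and volume $v$ satisfies $A^3/v^2\ge9F_*$. Equality holds only for polyhedra similar to $P(X_*)$.
\end{theorem}

\section{The relaxation and lower bound}\label{sec:relax}

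\subsection{Delaunay triangles}

Let $X$ be a layout. Triangulate the faces of $\conv X$ without new vertices, and project them onto $S^2$. By Euler's formula there are sixty triangles, and the vertex degrees $k_x$ satisfy
\begin{equation}\label{eq:euler}
\sum_{x\in X}(6-k_x)=12.
\end{equation}
The open cap bounded by the circumcircle of a triangle contains no point of $X$. Its radius $R$ therefore satisfies $R\le\rho(X)<90\dg$.

For a triangle $\Delta$ with angles $\alpha_1\ge\alpha_2\ge\alpha_3$ and area $2\eps$, put
\[
T=\tan^2R,\qquad \theta_i=90\dg+\eps-\alpha_i,\qquad t_i=\tan\theta_i .
\]
Then $\alpha_i=\theta_j+\theta_k$ for $\{i,j,k\}=\{1,2,3\}$. The number $\theta_i\in(-90\dg,90\dg)$ is the signed angle, at either end of side $i$, between that side and the direction of the circumcenter. Here side $i$ is opposite $\alpha_i$. Only $\theta_1$ can be negative, and we call $\Delta$ \emph{obtuse} when it is. Let $p_i$ be the tangent of half the length of side $i$.

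\begin{lemma}[Triangle formulas]\label{lem:formulas}
\begin{enumerate}
\item[(a)] We have $p_i=\tan R\cos\theta_i$, $\sum_i\arctan(t_i\cos R)=90\dg$, and $\sin\eps=T\prod_i\cos\theta_i$.
\item[(b)] For any $i$, put $\alpha=\alpha_i$ and $\tau=p_jp_k$. Then
\[
\eps=\arg(1+\tau e^{\mathrm i\alpha}),\qquad \tau\le T\cos^2(\alpha/2),
\]
and equality holds in the second relation only if $\alpha_j=\alpha_k$.
\item[(c)] The two signed angles $\theta,\theta'$ at a common side of two triangles satisfy $\theta+\theta'\ge0$. Moreover $F(X)=\sum_\Delta F(\Delta)$, where
\[
F(\Delta)=\sum_ip_i^2t_i=\sin2\eps+\Phi\sin^2\eps,\qquad
\Phi=\sum_it_i+t_1t_2t_3=2\sum_it_i-T\cot\eps .
\]
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:formulas}.

\subsection{The degree constraint}

The average angle of the sixty triangles is $64\dg$, but at least one angle at a vertex of degree five is $72\dg$ or more. We record this with the function
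\[
\psi(\alpha)=\min_{n=0,1,2,\dots}\bigl\{25\dg n+(\alpha-67\dg(n+1))_+\bigr\}.
\]
It vanishes up to $67\dg$, has slope one on $[67\dg,92\dg]$ and $[134\dg,159\dg]$, and is constant on the remaining parts of $[0,180\dg]$. In particular, $\psi(\alpha)\le(\alpha-67\dg)_+$. Define the \emph{charge} of a triangle by $\Pi=\sum_i\psi(\alpha_i)$. The reference triangle has charge $5\dg$.

\begin{lemma}[Degree constraint]\label{lem:degree}
For every layout, $\sum_\Delta\Pi\ge60\cdot5\dg$.
\end{lemma}

\begin{proof}
Consider a vertex of degree $k$. For each of its angles choose a minimizing integer in the definition of $\psi$, and let $n$ be the sum of these integers. The angles add to $360\dg$, so their $\psi$-values add to at least
\[
25\dg n+(360\dg-67\dg(k+n))_+=25\dg n+(67\dg m-42\dg)_+,\qquad m=6-k-n.
\]
Every integer $m$ satisfies $(67m-42)_+\ge25m$. Hence the vertex contributes at least $25\dg(6-k)$. Now use \eqref{eq:euler}.
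\end{proof}

\subsection{Lagrange multipliers and the lower bound}

The relaxation keeps three facts: there are sixty triangles, $\sum\eps=60\cdot6\dg$, and $\sum\Pi\ge60\cdot5\dg$. We give the second a price $\lambda\in\mathbb R$ and the third a price $\kappa\ge0$.

\begin{lemma}[Lagrange bound]\label{lem:lagrange}
Let $c_*$ be a real number. Suppose that numbers $c(\Delta)$, attached to the triangles of a layout $X$, satisfy
\begin{equation}\label{eq:price}
c(\Delta)\ge c_*+\lambda(\eps-6\dg)+\kappa(\Pi-5\dg),
\end{equation}
with equality only if $\Delta$ is congruent to $\Delta_*$. Then $\sum c(\Delta)\ge60c_*$, with equality only if $X$ is congruent to $X_*$.
\end{lemma}

\begin{proof}
Sum \eqref{eq:price} and apply Lemma~\ref{lem:degree}. In the case of equality, every triangle is congruent to $\Delta_*$. The only nonnegative integer solutions of $72a+60b=360$ are $(5,0)$ and $(0,6)$, so all angles at a vertex are equal. Adjacent triangles are therefore mirror images in their common side. One triangle thus determines the whole triangulation, and the same reflections generate the triangulation of $X_*$.
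\end{proof}

It remains to verify \eqref{eq:price} for three costs. The multipliers are chosen separately for each.

\section{Proofs of Theorems 1 and 2: covering and volume}\label{sec:two}

Let $j$ be the number of angles of $\Delta$ that exceed $67\dg$. Then $\Pi=0$ if $j=0$, and
\begin{equation}\label{eq:types}
\Pi\le\alpha_1-67\dg\ \ (j=1),\qquad
\Pi\le46\dg+2\eps-\alpha_3\ \ (j=2),\qquad
\Pi\le2\eps-21\dg\ \ (j=3).
\end{equation}

\subsection{Covering}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Suppose first that $X$ has 32 points and $\rho(X)\le R_*$. Then $X$ is a layout, and every triangle has $T\le T_*$. Put $b=T_*/2=0.0874096$. By Lemma~\ref{lem:formulas}(b), each angle $\alpha$ of a triangle satisfies
\[
\eps\le E(\alpha):=\arg\bigl(1+b(1+\cos\alpha)e^{\mathrm i\alpha}\bigr).
\]
We have $E(72\dg)=6\dg$ and, with $u=\cos\alpha$,
\[
E'(\alpha)=\frac{b(1+u)\{2u-1+b(1+u)\}}{1+2bu(1+u)+b^2(1+u)^2}.
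\]
This is a nonconstant ratio of quadratics in $u$, so $E'$ takes each value at most twice on $[0,180\dg]$. The function $E$ increases up to $\alpha=64.08\dg$, where it attains its maximum $6.1131\dg$.

Set $\kappa=-E'(72\dg)=0.0282455$. We claim that
\begin{equation}\label{eq:cov}
\eps+\kappa(\Pi-5\dg)\le6\dg,
\end{equation}
with equality only for $\Delta_*$. The case $j=3$ cannot occur, since it requires $2\eps>21\dg$. If $j=0$, the inequality is strict because $5\dg\kappa>0.14\dg$.

If $j=1$, the left side of \eqref{eq:cov} is at most $g(\alpha_1)$, where $g(\alpha)=E(\alpha)+\kappa(\alpha-72\dg)$. The derivative $g'$ is positive at $0$ and $180\dg$, zero at $72\dg$, and negative at $90\dg$, where $E'=-0.079$. Since $g'$ has at most two zeros, $g$ can be maximal only at $72\dg$ or $180\dg$. The values there are $6\dg$ and $108\dg\kappa<6\dg$. Equality in \eqref{eq:cov} forces $\alpha_1=72\dg$, $\eps=6\dg$, and $\alpha_2=\alpha_3$.

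If $j=2$, the left side is at most $(1+2\kappa)E(\alpha_3)+\kappa(41\dg-\alpha_3)$. We have
\[
E'(56\dg)=0.0296,\qquad \kappa/(1+2\kappa)=0.0267,\qquad E'(57\dg)=0.0260 .
\]
The derivative of this bound is positive at $0$, negative at $180\dg$, and has at most two zeros. It therefore changes sign once, between $56\dg$ and $57\dg$. Since $E(57\dg)=6.0212\dg$, the bound is at most $(1+2\kappa)E(57\dg)-15\dg\kappa<5.94\dg$.

Inequality \eqref{eq:cov} is \eqref{eq:price} with $c(\Delta)=c_*=0$ and $\lambda=1$. The equality case of Lemma~\ref{lem:lagrange} shows that $X$ is congruent to $X_*$. Finally, a smaller set with covering radius at most $R_*$ could be enlarged to a 32-point set not congruent to $X_*$, which we have just excluded.
\end{proof}

\subsection{Volume}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
A polyhedron in the unit ball with volume at least $v_*>2\pi/3$ has the origin in its interior. Project its vertices radially onto $S^2$, and add points if necessary. This gives a layout $X$ whose convex hull contains the polyhedron, so it suffices to treat layouts.

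Let $D(\Delta)$ be six times the volume of the tetrahedron spanned by the origin and the vertices of $\Delta$. It is the product of the sines of two sides and of their included angle. In the notation of Lemma~\ref{lem:formulas}(b),
\[
D(\Delta)=\frac{4\tau\sin\alpha}{(1+p_j^2)(1+p_k^2)}\le\frac{4\tau\sin\alpha}{(1+\tau)^2},
\]
with equality only if $p_j=p_k$. For $1<S<4$ and each angle $\alpha$ of $\Delta$, it follows that
\begin{equation}\label{eq:m}
D(\Delta)-S\eps\le m_S(\alpha):=\max_{\tau>0}\Bigl\{\frac{4\tau\sin\alpha}{(1+\tau)^2}-S\arg(1+\tau e^{\mathrm i\alpha})\Bigr\}.
\end{equation}
The $\tau$-derivative of the expression in braces is
\[
\sin\alpha\Bigl\{\frac{4(1-\tau)}{(1+\tau)^3}-\frac S{1+2\tau\cos\alpha+\tau^2}\Bigr\}.
\]
It is negative for $\tau\ge1$. For $\tau<1$ it has the sign of $\cos\alpha-U_S(\tau)$, where
\[
U_S(\tau)=\frac1{2\tau}\Bigl\{\frac{S(1+\tau)^3}{4(1-\tau)}-1-\tau^2\Bigr\}.
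\]
The expansion $(1+\tau)^3/(1-\tau)=1+4\tau+7\tau^2+8\tau^3+\cdots$ shows that $U_S$ increases from $-\infty$ to $\infty$. Thus the maximizer in \eqref{eq:m} is the unique solution of $U_S(\tau)=\cos\alpha$, and it decreases with $\alpha$. Differentiating in $\alpha$ at this maximizer gives
\[
m_S'(\alpha)=\frac{4\tau^2(2\cos\alpha-1+\tau)}{(1+\tau)^3}
=\frac{S\tau}{1-\tau}-\frac{4\tau}{(1+\tau)^2}=:h_S(\tau).
\]
The function $h_S$ is strictly convex on $[0,1)$, with $h_S(0)=0$ and $h_S'(0)<0$.

Choose $S$ so that $U_S(\tau_*)=\cos72\dg$, and put $\kappa=-h_S(\tau_*)$ and $m_*=m_S(72\dg)$. Then
\[
S=2.773910,\qquad\kappa=0.010123,\qquad m_*=D(\Delta_*)-6\dg S=0.060004 .
\]
We claim that
\begin{equation}\label{eq:vol}
D(\Delta)-S\eps+\kappa(\Pi-5\dg)\le m_*,
\end{equation}
with equality only for $\Delta_*$.

If $j=1$, the left side is at most $g(\alpha_1)$, where $g(\alpha)=m_S(\alpha)+\kappa(\alpha-72\dg)$. Since $h_S(0.1)<-\kappa$, the zeros of $h_S+\kappa$ are $\tau_*=0.11442$ and one number below $0.1$. Hence $g$ increases up to $72\dg$, then decreases, and changes direction at most once more. Its limit at $180\dg$ is $108\dg\kappa<m_*$. This proves \eqref{eq:vol}, and equality forces $\alpha_1=72\dg$, $\tau=\tau_*$, and $p_2=p_3$.

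For $j=0,2,3$, relations \eqref{eq:types} and \eqref{eq:m} reduce the claim to an upper bound on $\max_\alpha\{m_{S'}(\alpha)-s\alpha\}$, with $(S',s)$ as below. Since $s\ge0$, convexity of $h_{S'}$ places the maximum at the unique positive root of $h_{S'}(\tau)=s$.
\begin{center}
\begin{tabular}{@{}cccccc@{}}
\toprule
$j$ & $(S',s)$ & $\tau$ & $\alpha$ & maximum & required bound\\
\midrule
0 & $(S,0)$ & 0.12395 & $64.02\dg$ & 0.06074 & $m_*+5\dg\kappa=0.06089$\\
2 & $(S-2\kappa,\kappa)$ & 0.13465 & $57.68\dg$ & 0.05214 & $m_*-41\dg\kappa=0.05276$\\
3 & $(S-2\kappa,0)$ & 0.12646 & $64.10\dg$ & 0.06289 & $m_*+26\dg\kappa=0.06460$\\
\bottomrule
\end{tabular}
\end{center}
All three inequalities are strict. Lemma~\ref{lem:lagrange}, with $c=-D$ and $\lambda=-S$, completes the proof.
\end{proof}

\section{Proof of Theorem 3: construction of the multipliers}\label{sec:iso}

The cost $F(\Delta)$ has a negative term when $\Delta$ is obtuse. We first treat triangles that are not obtuse. We then move cost from their neighbors into obtuse triangles. A preliminary estimate limits the size of all triangles.

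\begin{lemma}[Radius bound]\label{lem:radius}
If a layout satisfies $F(X)\le F_*$, then $\rho(X)\le32.5\dg$.
\end{lemma}

The proof is in Appendix~\ref{app:radius}. In the rest of this section every triangle has $R\le32.5\dg$, so $\tan R<0.6371$ and $T<0.406$.

\begin{lemma}[Size of the charge]\label{lem:charge}
We have $\Pi\le50\dg$. If $\theta_3\le68\dg$ then $\Pi\le32.8\dg$, and if $\theta_3\le63\dg$ then $\Pi\le29.1\dg$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:formulas}(a) gives $\sin\eps\le0.406\cos^2(\alpha_3/2)\cos\theta_3$, so $\eps<24\dg$. If $j=3$, then $\Pi<27\dg$ by \eqref{eq:types}. If $j\le1$, then $\Pi=\psi(\alpha_1)\le\psi(2\theta_3)$. This is at most $50\dg$, and at most $27\dg$ when $\theta_3\le68\dg$.

If $j=2$, then $\Pi\le\theta_3+\eps-44\dg$. The function $\theta+\arcsin(a\cos\theta)$ is increasing for $0<a<1$. Taking $a=0.406$ gives $\Pi\le46\dg$ in general and $\Pi\le32.8\dg$ for $\theta_3\le68\dg$. If $\theta_3\le63\dg$, then $\alpha_3>27\dg$. We may then take $a=0.406\cos^213.5\dg$, which gives $\Pi\le29.1\dg$.
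\end{proof}

\subsection{Prices of area and angle}

For an isosceles triangle with apex angle $\alpha$, the function $\Phi$ of Lemma~\ref{lem:formulas} equals
\begin{equation}\label{eq:Phi0}
\Phi_0(\alpha,\eps)=2t+s(1+t^2),\qquad t=\tan(\alpha/2),\quad s=\tan(90\dg+\eps-\alpha).
\end{equation}
We choose $\lambda$ and $\kappa$ to be the partial derivatives of $\sin2\eps+\Phi_0\sin^2\eps$ in $\eps$ and $\alpha$, respectively, at $(\alpha,\eps)=(72\dg,6\dg)$. Put $L(\Delta)=F(\Delta)-\lambda\eps$ and $L_*=L(\Delta_*)$. Then
\[
\lambda=2.4198432,\qquad\kappa=0.00209088,\qquad L_*=-0.0221845 .
\]
Inequality \eqref{eq:price} becomes
\begin{equation}\label{eq:target}
L\ge L_*+\kappa(\Pi-5\dg).
\end{equation}
By Lemma~\ref{lem:charge}, the right side is always less than $-0.0205$.

\begin{lemma}[Triangles that are not obtuse]\label{lem:acute}
If $\Delta$ is not obtuse, then $L(\Delta)$ satisfies \eqref{eq:target}, with equality only for $\Delta_*$.
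\end{lemma}

The proof is in Appendix~\ref{app:acute}.

\subsection{Side triangles}\label{sec:side}

To treat obtuse triangles, we split $L$ into contributions of single sides. Put $\mu=2.43$ and
\[
\Psi(r)=r^2+\frac\mu{\sqrt{1+r^2}}-\lambda .
\]
For $p>0$ and $|\theta|<90\dg$, define
\[
\Gamma(p,\theta)=\int_0^\theta\Psi(p\sec\varphi)\dd\varphi
=p^2\tan\theta+\mu\arctan\frac{\tan\theta}{\sqrt{1+p^2\sec^2\theta}}-\lambda\theta .
\]
Lemma~\ref{lem:formulas}(a) and the identity $\sum\theta_i=90\dg+\eps$ give
\begin{equation}\label{eq:split}
L(\Delta)=C+\sum_i\Gamma(p_i,\theta_i),\qquad C=(\lambda-\mu)\frac\pi2>L_*+0.006230 .
\end{equation}

As a function of $z=\sqrt{1+r^2}$, the integrand is $z^2+\mu/z-1-\lambda$, which is strictly convex. Its zeros correspond to $r_-=0.252$ and $r_+=0.467117$, with $z_+=1.103720$. Thus $\Psi$ is negative exactly on $(r_-,r_+)$. Put $V(p)=\Gamma(p,\arccos(p/r_+))$ for $p\le r_+$, and $V(p)=0$ for $p>r_+$. The sign pattern implies
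\begin{equation}\label{eq:side}
\Gamma(p,\theta)\ge\min\{0,V(p)\}\qquad\text{for all }\theta\ge0 .
\end{equation}
Since $\Psi(r_+)=0$, differentiation gives
\[
V'(p)=2\sqrt{r_+^2-p^2}\;\frac{p^2-p_*^2}{1+p^2},\qquad
p_*=\sqrt{\frac\mu{2z_+}-1}=0.317526 .
\]
So $V$ decreases on $(0,p_*)$ and increases on $(p_*,r_+)$. Direct evaluation gives
\begin{equation}\label{eq:Vvalues}
V(p_*)>-0.002670,\qquad V(0.29)>-0.002515,\qquad V(0.24)>-0.001415 .
\end{equation}

\subsection{Arbitrary triangles}

Consider a side with parameter $p$ and signed angles $\theta'<0<\theta$. It is the longest side of an obtuse triangle, and $\theta\ge|\theta'|$ by Lemma~\ref{lem:formulas}(c). If
\[
p\ge0.29\qquad\text{and}\qquad\Gamma(p,\theta')<0,
\]
we make a \emph{transfer}. In \eqref{eq:split}, replace the term $\Gamma(p,\theta')$ of the obtuse triangle by $0$, and replace the term $\Gamma(p,\theta)$ of its neighbor by
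\[
\Gamma(p,\theta)+\Gamma(p,\theta')=\int_{|\theta'|}^\theta\Psi(p\sec\varphi)\dd\varphi .
\]
This new term is nonnegative. Indeed, $p>r_-$ and $\Gamma(p,|\theta'|)>0$ force $p\sec\theta'>r_+$.

Let $\widetilde L(\Delta)$ be the value of \eqref{eq:split} after all transfers. Then $\sum\widetilde L=\sum L$, and every term with $\theta_i\ge0$ still obeys the bound \eqref{eq:side}.

\begin{lemma}[Prices]\label{lem:prices}
For every triangle, $\widetilde L(\Delta)$ satisfies \eqref{eq:target}, with equality only for $\Delta_*$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:acute} covers triangles that are not obtuse and take part in no transfer. Two cases remain.

\textbf{1. The triangle is obtuse and $p_1<0.29$.} Side 1 is the longest, so there is no transfer and $\widetilde L=L$. Since $\alpha_1>90\dg+|\theta_1|$, Lemma~\ref{lem:formulas}(b) gives
\[
p_2p_3\le T(1-\sin|\theta_1|)/2\le p_1^2/2 .
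\]
Hence $\sin\eps=p_2p_3\cos\theta_1<0.043$ and $T\sin\eps=p_1p_2p_3\tan R<0.0078$.

Put $a=t_1+t_2+t_3$ and $m=t_2+t_3$, so $m>a>0$. By \eqref{eq:sym} below,
\[
1<t_1t_2+t_1t_3+t_2t_3\le(a-m)m+m^2/4\le a^2/4 .
\]
Thus $a>2$. The second formula for $\Phi$ now gives
\[
L\ge\sin2\eps+4\sin^2\eps-\lambda\eps-T\sin\eps\ge3.9\eps^2-0.42\eps-0.0078>-0.0192 .
\]
This exceeds the right side of \eqref{eq:target}.

\textbf{2. The triangle takes part in a transfer, or is obtuse with $p_1\ge0.29$.} In either situation some side with $p\ge0.29$ has a nonnegative term, and we can choose it so that the other two sides have $\theta_i\ge0$. Their terms are bounded by \eqref{eq:side}.

If $\theta_3>63\dg$, then $p_3<0.6371\cos63\dg<0.29$, so side 3 is one of these other two sides. If $\theta_3>68\dg$, then $p_3<0.24$. Combining \eqref{eq:split}, \eqref{eq:Vvalues}, and Lemma~\ref{lem:charge} gives the following bounds.
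\begin{center}
\begin{tabular}{@{}ccc@{}}
\toprule
range & $\widetilde L-L_*$ exceeds & $\kappa(\Pi-5\dg)$ is less than\\
\midrule
$\theta_3\le63\dg$ & 0.000890 & 0.000880\\
$63\dg<\theta_3\le68\dg$ & 0.001045 & 0.001015\\
$\theta_3>68\dg$ & 0.002145 & 0.001643\\
\bottomrule
\end{tabular}
\end{center}
In each row \eqref{eq:target} is strict.
\end{proof}

\subsection{Completion of the proof of Theorem 3}

We use the theorem of Lindel\"of (1869): among convex polyhedra with prescribed outer face normals, $A^3/v^2$ is minimized exactly by those circumscribed about a ball. It therefore suffices to consider a polyhedron $P$ circumscribed about $S^2$, for which $A^3/v^2=9A$.

Suppose that $A\le F_*$. Add tangent planes if necessary to obtain a layout $X$ with $P(X)\subset P$. Then $F(X)\le A\le F_*$, so Lemmas~\ref{lem:radius} and~\ref{lem:prices} apply. The costs $c(\Delta)=\widetilde L(\Delta)+\lambda\eps$ add to $F(X)$ and satisfy \eqref{eq:price} with $c_*=F_*/60$. Lemma~\ref{lem:lagrange} gives $F(X)=A=F_*$ and shows that $X$ is congruent to $X_*$. The nested polyhedra $P(X)$ and $P$ have equal volumes, so they coincide. \qed

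\section{Numerical implications of the bounds}\label{sec:num}

The table compares the exact optima with the bounds of Fejes T\'oth, which correspond to sixty equilateral triangles with angles $64\dg$.
\begin{center}
\begin{tabular}{@{}lcc@{}}
\toprule
problem, $N=32$ & classical bound & exact optimum\\
\midrule
covering radius & $\ge22.4889\dg$ & $22.6905\dg$\\
inscribed volume & $\le3.51217$ & $3.50487$\\
quotient $36\pi v^2/A^3$ & $\le0.90643$ & $0.90580$\\
\bottomrule
\end{tabular}
\end{center}
In each row, the degree constraint accounts for the whole gap.

\section{Conclusion}

The icosahedral layout of 32 points is the unique optimum for covering, for inscribed volume, and for the isoperimetric quotient. The proofs use no information about the combinatorial type beyond Euler's formula and the integrality of degrees. The conclusion does not extend to every measure of uniformity, since the best known packing of 32 equal caps has a larger minimum distance than $X_*$ (Danzer, 1986). Our relaxation is exact because the reference triangles are all congruent. Candidates with several triangle shapes, such as Goldberg's polyhedron with 42 faces, are not covered here. They appear to need further prices that match side lengths across edges.

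\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Berman, J.~D., and K.~Hanes (1970). Volumes of polyhedra inscribed in the unit sphere in $E^3$. \emph{Math. Ann.} 188, 78--84.

Borodachov, S. (2022). Optimal antipodal configuration of $2d$ points on a sphere in $\mathbb R^d$ for covering. arXiv:2210.12472.

Chen, X., and W.~Xie (2026). Asymptotic optimality of hexagonal layouts in Euclidean location--routing. arXiv:2611.38388.

Chung, P.~N., M.~A. Fernandez, Y.~Li, M.~Mara, F.~Morgan, et al.\ (2012). Isoperimetric pentagonal tilings. \emph{Notices Amer. Math. Soc.} 59, 632--640.

Danzer, L. (1986). Finite point-sets on $S^2$ with minimum distance as large as possible. \emph{Discrete Math.} 60, 3--66.

Edelsbrunner, H., A.~Glazyrin, O.~R. Musin, and A.~Nikitenko (2017). The Voronoi functional is maximized by the Delaunay triangulation in the plane. \emph{Combinatorica} 37, 887--910.

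Fejes T\'oth, G. (1969). Kreis\"uberdeckungen der Sph\"are. \emph{Studia Sci. Math. Hungar.} 4, 225--247.

Fejes T\'oth, L. (1948). The isepiphan problem for $n$-hedra. \emph{Amer. J. Math.} 70, 174--180.

Fejes T\'oth, L. (1953). \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}. Springer.

Goldberg, M. (1935). The isoperimetric problem for polyhedra. \emph{T\^ohoku Math. J.} 40, 226--236.

Gomory, R.~E. (1960). An algorithm for the mixed integer problem. RAND report RM-2597.

Hardin, R.~H., N.~J.~A. Sloane, and W.~D. Smith. Tables of spherical coverings and maximal volume spherical codes. Published electronically at neilsloane.com.

Hoehner, S., and J.~Ledford (2026). The maximum volume polytope with nine vertices inscribed in the sphere. arXiv:2608.04392.

Lindel\"of, L. (1869). Propri\'et\'es g\'en\'erales des poly\`edres qui, sous une \'etendue superficielle donn\'ee, renferment le plus grand volume. \emph{Bull. Acad. Sci. St. P\'etersbourg} 14.

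Schoen, A.~H. (1986). A defect-correction algorithm for minimizing the volume of a simple polyhedron which circumscribes a sphere. \emph{Proc. 2nd Symposium on Computational Geometry}, 159--168.

Sch\"utte, K. (1955). \"Uberdeckungen der Kugel mit h\"ochstens acht Kreisen. \emph{Math. Ann.} 129, 181--186.

Tarnai, T., and Zs.~G\'asp\'ar (1991). Covering a sphere by equal circles, and the rigidity of its graph. \emph{Math. Proc. Cambridge Philos. Soc.} 110, 71--89.

Tarnai, T., Zs.~G\'asp\'ar, and A.~Lengyel (2013). From spherical circle coverings to the roundest polyhedra. \emph{Philos. Mag.} 93, 3970--3982.

Wimmer, L. (2017). Covering the sphere with equal circles. \emph{Discrete Comput. Geom.} 57, 763--781.

\endgroup

\appendix
\section*{Appendices: Complete Proofs}

\section{Triangle formulas}\label{app:formulas}

\begin{proof}[Proof of Lemma~\ref{lem:formulas}]
Consider the right triangle formed by the circumcenter, the midpoint of side $i$, and an endpoint of that side. It gives $p_i=\tan R\cos\theta_i$. It also gives $\cot\beta_i=t_i\cos R$, where $2\beta_i$ is the central angle of the arc of the circumcircle cut off by side $i$. Since $\sum\beta_i=180\dg$, we obtain $\sum\arctan(t_i\cos R)=90\dg$.

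Let $s_1,s_2,s_3$ be the elementary symmetric functions of the $t_i$. The last identity says that $s_2\cos^2R=1$. Expanding the sine and cosine of $\sum\theta_i=90\dg+\eps$ then yields
\begin{equation}\label{eq:sym}
s_2=1+T,\qquad\sin\eps=T\prod_i\cos\theta_i,\qquad s_1-s_3=T\cot\eps .
\end{equation}
This proves (a).

For (b), we have $\tau=T\cos\theta_j\cos\theta_k=\tfrac12T\{\cos\alpha+\cos(\alpha_j-\alpha_k)\}$, which gives the inequality and its equality case. Also $\tau=\sin\eps/\sin(\alpha-\eps)$ with $0<\eps<\alpha$. This is equivalent to $\eps=\arg(1+\tau e^{\mathrm i\alpha})$.

For (c), the inequality $\theta+\theta'\ge0$ says that neither triangle has a vertex inside the circumscribed cap of the other. The vertices of $P(X)$ lie on the rays through the circumcenters. In the face tangent at $x$, the edge dual to a side $xx'$ lies at distance $p$ from $x$ and has length $p(\tan\theta+\tan\theta')$. Joining this edge to $x$ and to $x'$ gives two side triangles of total area $p^2(\tan\theta+\tan\theta')$. Summing over the sides gives $F(X)=\sum_\Delta\sum_ip_i^2t_i$. Finally, by \eqref{eq:sym},
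\[
\sum_ip_i^2t_i=T\sum_i\frac{t_i}{1+t_i^2}
=\frac{\sin^2\eps}T(s_1+s_1s_2-3s_3+s_2s_3)
=(s_1+s_3+2\cot\eps)\sin^2\eps .\qedhere
\]
\end{proof}

\section{The radius bound}\label{app:radius}

We use the spherical moment theorem (L.~Fejes T\'oth, 1953, Chapter~V). Let $X\subset S^2$ consist of $N$ points, not all in a closed hemisphere, and let $g$ be continuous and nondecreasing. Let $\Delta_0$ be the equilateral triangle of area $4\pi/(2N-4)$, with vertex set $X_0$. Then
\[
\int_{S^2}g(\dist(y,X))\dd y\ge(2N-4)\int_{\Delta_0}g(\dist(y,X_0))\dd y .
\]

\begin{proof}[Proof of Lemma~\ref{lem:radius}]
Radial projection gives $F(X)=\int_{S^2}f(\dist(y,X))\dd y$ with $f=\sec^3$. Put $g(r)=f(\min\{r,22.5\dg\})$. For $N=32$, the circumradius of $\Delta_0$ is $22.4889\dg$. The moment theorem therefore gives
\[
\int_{S^2}g(\dist(y,X))\dd y\ge60F(\Delta_0)>13.8635 .
\]
Suppose that some point is farther than $32.5\dg$ from $X$. A point at distance $r\le a:=10\dg$ from it is farther than $22.5\dg+a-r$ from $X$. We have $f'(22.5\dg)>1.575$, $f''>6.41$ beyond $22.5\dg$, and $\sin r\ge0.994r$ on $[0,a]$. The integral of $f-g$ is thus at least
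\[
2\pi\cdot0.994\,\bigl(1.575\,a^3/6+6.41\,a^4/24\bigr)>0.0102 .
\]
Hence $F(X)>13.8737>F_*$.
\end{proof}

\section{Triangles that are not obtuse}\label{app:acute}

\begin{proof}[Proof of Lemma~\ref{lem:acute}]
\textbf{1. Comparison with an isosceles triangle.} Put $\alpha=\alpha_1$ and $d=\alpha_2-\alpha_3$. Then $\Phi=2(\sin\alpha+t_1\cos d)/(\cos\alpha+\cos d)$, and so
\begin{equation}\label{eq:asym}
\Phi-\Phi_0(\alpha,\eps)
=\frac{2(\sin\alpha-t_1\cos\alpha)(1-\cos d)}{(1+\cos\alpha)(\cos\alpha+\cos d)}
\ge\frac{\sin\alpha-t_1\cos\alpha}{(1+\cos\alpha)^2}\,d^2 .
\end{equation}
Here we used $0<\cos\alpha+\cos d\le(1+\cos\alpha)\cos^2(d/2)$. The last coefficient is positive because $0\le\theta_1\le\alpha/2$.

In the notation of \eqref{eq:Phi0}, put $A=1+t^2$ and $B=1+s^2$. Then
\[
\partial_\alpha\Phi_0=As(t-s),\qquad\partial_\eps\Phi_0=AB .
\]
On $\eps<\alpha\le90\dg+\eps$, the function $\Phi_0$ therefore decreases up to the equilateral angle $60\dg+2\eps/3$ and increases afterward. Its minimum is $3t_0+t_0^3$, where $t_0=\tan(30\dg+\eps/3)$. Set
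\[
G(\alpha,\eps)=\sin2\eps+\Phi_0(\alpha,\eps)\sin^2\eps-\lambda\eps .
\]

\textbf{2. Very small or very large area.} By Step 1, $L$ is at least its value for the equilateral triangle of the same area, which is
\[
L_0(\eps)=\frac{3t_0(3t_0^2-1)}{1+t_0^2}-\lambda\eps .
\]
This function is convex, since $L_0'=3t_0^2+7-8/(1+t_0^2)-\lambda$ is increasing. Its values at $4\dg$, $6\dg$, and $8\dg$ are $-0.01978$, $-0.02235$, and $-0.01987$. Thus $L>-0.0205$ unless $4\dg\le\eps\le8\dg$. We assume this range from now on. Then $62\dg<\alpha\le98\dg$ and $\alpha_3<67\dg$.

\textbf{3. The second angle.} Suppose that $z=\alpha_2-67\dg>0$. Then $\alpha>67\dg$ and $\theta_1<31\dg$, so the coefficient of $d^2$ in \eqref{eq:asym} exceeds $0.35$. Also $d\ge3z+(21\dg-2\eps)$, whence $d^2\ge12z(21\dg-2\eps)$. The function $(21\dg-2\eps)\sin^2\eps$ is log-concave, and it exceeds $0.001$ at $4\dg$ and $8\dg$. Therefore
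\[
(\Phi-\Phi_0)\sin^2\eps\ge0.0042z>\kappa\psi(\alpha_2).
\]
In all cases $L\ge G(\alpha,\eps)+\kappa\psi(\alpha_2)$, strictly if $d>0$. It remains to prove
\begin{equation}\label{eq:G}
G(\alpha,\eps)\ge L_*+\kappa(\psi(\alpha)-5\dg),
\end{equation}
with equality only at $(72\dg,6\dg)$. On $[92\dg,90\dg+\eps]$, the function $G$ increases in $\alpha$ and $\psi$ is constant. We may thus assume that $62\dg\le\alpha\le92\dg$.

\textbf{4. Eliminating the area.} On the rectangle $[62\dg,92\dg]\times[4\dg,8\dg]$ we have $\Phi_0\ge2.05$, $\partial_\eps\Phi_0\ge1.36$, and $\partial_\eps^2\Phi_0\ge0$. Hence
\[
\partial_\eps^2G\ge4.1\cos16\dg-1.28\sin16\dg>3.5 .
\]
In what follows, $s$, $B$, and $\Phi_0$ are evaluated at $\eps=6\dg$. Let $y(\alpha)$ and $w(\alpha)$ be the increments of $\Phi_0$ and $AB$ from their values at $\alpha=72\dg$. With $\sigma=\sin^26\dg$, the choice of $\lambda$ gives
\[
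G(\alpha,6\dg)=L_*+\sigma y,\qquad\partial_\eps G(\alpha,6\dg)=y\sin12\dg+\sigma w .
\]
Minimizing the quadratic lower bound in $\eps$, we obtain
\begin{equation}\label{eq:one}
\frac{G(\alpha,\eps)-L_*}\sigma\ge y-0.57\,(|y|+0.053|w|)^2 .
\end{equation}

\textbf{5. The largest angle.} Put $\delta=\alpha-72\dg$ and $q=y'=As(t-s)$. Then $\kappa=\sigma q_*$ with $q_*=q(72\dg)=0.191363$, and $q'(72\dg)=0.9588$. Using $t'=A/2$ and $s'=-B$, we find
\[
\frac{q''}A=-3+3t^2s(t-s)-\tfrac32s^2(t-2s)^2-\bigl(3t^2-8ts+\tfrac{19}2s^2\bigr)
\le-3+\tfrac34t^4<0,
\]
since $t<1.04$. Thus $q$ is concave. Next, $w'=AB(t-2s)$ is increasing, because $w''=AB\{(t-2s)^2+A/2+2B\}$. Its values at $62\dg$ and $92\dg$ are $-1.48$ and $1.87$. Hence $|w|\le1.9|\delta|$.

Suppose that $67\dg\le\alpha\le92\dg$. Here $0<q\le q_*+0.96\delta$, so $|y|\le0.36|\delta|$. The subtracted term in \eqref{eq:one} is therefore at most $0.122\delta^2$. By concavity of $q$, the ratio
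\[
\frac{y-q_*\delta}{\delta^2}=\int_0^1(1-r)\,q'(72\dg+r\delta)\dd r
\]
is nonincreasing in $\delta$. At $\alpha=92\dg$ we have $y=0.08264$, and the ratio exceeds $0.129$. The right side of \eqref{eq:one} is thus at least $q_*\delta+0.007\delta^2$. Since $\psi(\alpha)-5\dg=\delta$, this proves \eqref{eq:G}. Equality requires $\delta=0$, and then strict convexity requires $\eps=6\dg$.

Finally, suppose that $62\dg\le\alpha\le67\dg$. The function $y$ has its minimum at $64\dg$, with $y(62\dg)=-0.0136$, $y(64\dg)=-0.0147$, and $y(72\dg)=0$. Hence $-0.0148\le y\le0$ and $0.053|w|\le0.018$. The right side of \eqref{eq:one} exceeds $-0.0155$, whereas $q_*(\psi(\alpha)-5\dg)=-5\dg q_*<-0.0166$. So \eqref{eq:G} is strict in this range.
\end{proof}

\end{document}
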